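# Varieties of general type with arbitrarily many cohomologically trivial automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N$ we construct a smooth complex projective threefold of general type with an automorphism of order $N$ acting trivially on rational cohomology. Together with a theorem of Cai, this settles a question of Jiang, Liu and Zhao: the groups of such automorphisms have bounded order in dimension $n$ if and only if $n\le2$. In dimension four we obtain free actions on varieties of maximal Albanese dimension, and in dimension eight we obtain actions that are trivial on integral cohomology. We also construct a smooth projective variety of general type that fibres over the circle, answering a question of Corrêa, Kollár, Schreieder and Wang.

## 1. Introduction

We work over $\mathbb C$. For $R=\mathbb Q$ or $\mathbb Z$, let $\operatorname{Aut}_R(X)$ be the group of automorphisms of $X$ acting trivially on $H^*(X,R)$. Jiang, Liu and Zhao asked the following [JLZ, Question 1.1].

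> Is there, for each $n$, a constant $M(n)$ such that $|\operatorname{Aut}_{\mathbb Q}(X)|\le M(n)$ for every smooth projective $n$-fold $X$ of general type?

**Previous results.** For curves the group is trivial. For surfaces the answer is yes, by Cai [Cai]. Catanese and Frapporti [CF] recently found a surface for which the group has order $192$.

For threefolds, building on work of Zhao [Zh], Jiang, Liu and Zhao proved boundedness when $q(X)\ge3$ and when $X$ has a Gorenstein minimal model. They also proved the sharp bound $4$ for threefolds of maximal Albanese dimension. Zhao gave unbounded examples among singular threefolds of maximal Albanese dimension, which is why the question requires smoothness.

We answer the question in all remaining dimensions.

**Theorem A.** *For every $N\ge1$ there is a smooth projective threefold $X$ of general type, with $h^{i,0}(X)=0$ for all $i>0$, such that $\mathbb Z/N\subset\operatorname{Aut}_{\mathbb Q}(X)$. Consequently, $M(n)$ exists if and only if $n\le2$.*

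In dimension four, boundedness fails even for varieties of maximal Albanese dimension.

**Theorem B.** *There is a smooth projective fourfold $X$ of general type and maximal Albanese dimension with the following property. For every $N$, there is a connected étale Galois cover $X^{(N)}\to X$ with group $(\mathbb Z/N)^2$ that induces an isomorphism on rational cohomology. In particular, $\operatorname{Aut}_{\mathbb Q}(X^{(N)})$ contains a freely acting $(\mathbb Z/N)^2$.*

These fourfolds have fixed Betti numbers and unbounded canonical volume. For threefolds, Cascini and Tasin [CT] proved that the Betti numbers bound the volume.

Our last result concerns the theorem of Popa and Schnell [PS] that every holomorphic one-form on a smooth projective variety of general type has a zero. Kotschick conjectured that a projective manifold fibring smoothly over the circle has a holomorphic one-form without zeros. This holds in dimension at most three (see [HS]), but Corrêa, Kollár, Schreieder and Wang disproved it in general [CKSW]. Their examples are not of general type, and they ask whether a smooth projective variety of general type can carry a real closed one-form without zeros.

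**Theorem C.** *In every dimension $n\ge8$ there is a smooth projective variety $V$ of general type and maximal Albanese dimension such that:*

1. *$V$ is a $C^\infty$ fibre bundle over $S^1$, and so has a real closed one-form without zeros;*
2. *for every $N$ prime to a fixed positive integer, $V$ has a connected cyclic étale cover $V^{(N)}$ of degree $N$ whose deck group lies in $\operatorname{Aut}_{\mathbb Z}(V^{(N)})$.*

**Methods and antecedents.** For Theorem A we construct a family of surfaces over $\mathbb C^*$ with smooth total space and one singular fibre, whose rational cohomology is nevertheless locally constant. Cyclic base change then increases the canonical volume without creating cohomology on which the relevant deck transformations can act.

The surfaces are mixed quotients of a product of curves, related to those in [CaF]. The singular fibre was suggested by the irreducible degenerations of Mumford [Mu], Stix–Vdovina [SV] and Soukhanov [So].

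Theorems B and C use quotients of products of curves in the tradition of Ein–Lazarsfeld [EL] and Debarre–Jiang–Lahoz [DJL]. The choice of groups was guided by the idea of Corrêa and Kollár [CK] of killing vanishing cohomology by a twist along an elliptic curve.

Throughout, $e$ denotes the topological Euler characteristic. For a finite group $G$ acting on a projective variety $T$, we use the formula

$$
e(T/G)=\frac1{|G|}\sum_{g\in G}e(T^g).\tag{1}
$$

## 2. A singular family with locally constant cohomology

Let $B=\mathbb C^*$, with coordinate $t$. A subscript $t$ denotes the fibre over $t$.

### 2.1. A family of curves

Let $\mathcal C\to B$ be the family of projective hyperelliptic curves of arithmetic genus $7$ given by

$$
C_t:\qquad y^2=(x^8-1)^2+4tx^8 .
$$

The chart at infinity has coordinates $(1/x,\,y/x^8)$ and the same equation.

For $t\ne1$ the fibre is smooth. The fibre $C_1$ consists of the two rational curves $y=\pm(x^8+1)$, which meet at the eight nodes $x^8=-1$. At each node the functions $(y\pm(x^8+1))/(2x^4)$ are local coordinates on $\mathcal C$, and their product is $t-1$. Thus $\mathcal C$ is smooth, and

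$$
e(C_t)=-12\quad(t\neq1),\qquad e(C_1)=-4 .
$$

The automorphisms

$$
\iota(x,y)=(x,-y),\qquad r(x,y)=(ix,y),\qquad a(x,y)=(1/x,\;y/x^8)
$$

generate a group $\Lambda=\langle\iota\rangle\times\langle r,a\rangle$ of order $16$, where $\langle r,a\rangle$ is dihedral of order $8$. Both $r$ and $a$ preserve each component of $C_1$, and $\iota$ exchanges the two components.

Let $S\subset\mathcal C$ be the union of the four sections on which $x\in\{0,\infty\}$. We need two facts about fixed points.

* For $j\not\equiv0\pmod 4$, the fixed locus of $r^j$ is $S$, and $\iota r^j$ has no fixed point.
* No element $\iota r^ja$ has a fixed point. Indeed, a fixed point would satisfy $x^2=i^j$, hence $x^8=1$. Then $y^2=4t\ne0$, and the automorphism sends $y$ to $-y$.

### 2.2. A group acting on the fibre square

Define an automorphism $\varphi$ of $\Lambda$ by

$$
\varphi(\iota)=\iota r^2,\qquad\varphi(r)=r,\qquad\varphi(a)=\iota ar .
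$$

These images satisfy the defining relations of $\Lambda$, and $\varphi^2=\mathrm{id}$. On $P=\mathcal C\times_B\mathcal C$, put

$$
u_h(p,q)=(hp,\varphi(h)q),\qquad m_h(p,q)=(hq,\varphi(h)p)\qquad(h\in\Lambda).
$$

Since $\varphi^2=\mathrm{id}$, these maps form a group $G$ of order $32$.

Let $\Sigma=S\times_BS$. It is a disjoint union of $16$ sections, which $G$ permutes. For $d\in\Lambda$, let $\Gamma_d=\{(p,dp)\}\subset P$ be the graph of $d$.

**Lemma 2.1.**

1. *If $1\ne h\in\langle r\rangle$, the fixed locus of $u_h$ is $\Sigma$. If $h\notin\langle r\rangle$, it is empty.*
2. *The map $m_h$ is an involution exactly for the four elements $h\in\langle\iota r\rangle$. Its fixed locus is then $\Gamma_{h^{-1}}$.*
3. *The fixed locus of any other $m_h$ is a union of sections in $\Sigma$. It is empty if $h\notin\langle\iota,r\rangle$.*

*Proof.* If $h\notin\langle r\rangle$ has a fixed point on $\mathcal C$, then $h=\iota$ or $h=r^ja$. Correspondingly, $\varphi(h)=\iota r^2$ or $\varphi(h)=\iota r^{j-1}a$, and neither has a fixed point. This proves (1).

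We have $m_h^2=u_{h\varphi(h)}$, and

$$
h\varphi(h)=
\begin{cases}
r^{2(j+\epsilon)}&\text{if }h=\iota^\epsilon r^j,\\
\iota r^{1-2\epsilon}&\text{if }h=\iota^\epsilon r^ja.
\end{cases}
$$

Statements (2) and (3) follow from this and (1). ∎

We call the four involutions in (2) the *reflections* of $G$. By (1), the stabilizer of a point of $P\setminus\Sigma$ is either trivial or generated by one reflection.

### 2.3. A projective small resolution

The singularities of $P$ are the $64$ ordinary double points $(p,q)$, where $p$ and $q$ are nodes of $C_1$. We need a small resolution that is both projective and $G$-equivariant.

Let $D=\langle\iota r,a\rangle$, a $\varphi$-invariant subgroup of index two in $\Lambda$. It acts on $x$ by the eight maps $x\mapsto i^jx^{\pm1}$. It therefore acts simply transitively on the nodes of $C_1$. Put

$$
W=\bigcup_{d\in D}\Gamma_d .
$$

The map $m_1$ sends $\Gamma_d$ to $\Gamma_{d^{-1}}$, and $u_h$ sends $\Gamma_d$ to $\Gamma_{\varphi(h)dh^{-1}}$. Since $\varphi$ acts trivially on $\Lambda/D$, the reduced Weil divisor $W$ is $G$-invariant. Exactly one component of $W$ passes through each singular point of $P$.

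Let $Z\to P$ be the blow-up of $W$. It is projective and $G$-equivariant. It is an isomorphism over the smooth locus of $P$, where $W$ is Cartier.

Consider a singular point $(p,dp)$ with $d\in D$. Choose coordinates $(\xi,\eta)$ at $p$ with $\xi\eta=t-1$, and transport them to $dp$ by $d$. Then $P$ has the local equation $\xi_1\eta_1=\xi_2\eta_2$. Setting $\xi_\pm=\xi_1\pm\xi_2$ and $\eta_\pm=\eta_1\pm\eta_2$, we get

$$
P=\{\xi_+\eta_-+\xi_-\eta_+=0\},\qquad W=\{\xi_-=\eta_-=0\}.
$$

One chart of $Z$ has coordinates $(\xi_+,\xi_-,w)$, with $\eta_-=w\xi_-$ and $\eta_+=-w\xi_+$. The other chart is symmetric. Thus $Z$ is smooth, and each double point is replaced by a $\mathbb P^1$.

Suppose a reflection fixes this double point. Its fixed graph is a component of $W$, because $\langle\iota r\rangle\subset D$, so that graph is $\Gamma_d$. The reflection therefore exchanges $(\xi_1,\eta_1)$ with $(\xi_2,\eta_2)$. On $Z$ it acts by

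$$
(\xi_+,\xi_-,w)\longmapsto(\xi_+,-\xi_-,w).\tag{2}
$$

Hence the fixed locus of each reflection on $Z$ is a smooth divisor. It is the full preimage of the corresponding graph, and it contains eight exceptional curves. Let $R\subset Z$ be the sum of these four divisors.

### 2.4. The quotient

Put $Y=Z/G$. The ramification divisor of $Z\to Y$ is $R$.

**Lemma 2.2.** *The variety $Y$ is smooth away from the image of $\Sigma$. Along that image it is locally, over $B$, the product of $B$ with a surface singularity of type $A_1$ or $A_3$.*

*Proof.* The first statement follows from Lemma 2.1 and (2).

Along a section in $\Sigma$, use the coordinates $(x_1^{\pm1},x_2^{\pm1},t)$. The stabilizer acts linearly on the first two coordinates.

Suppose $\{x_1,x_2\}=\{0,\infty\}$ on the section. No $m_h$ with $h\in\langle\iota,r\rangle$ fixes it. By Lemma 2.1 the stabilizer is $\langle u_r\rangle=\langle\operatorname{diag}(i,-i)\rangle$, and the quotient has type $A_3$.

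Otherwise the section is $(p,p)$ or $(p,\iota p)$, and it is fixed by the reflection $m_1$ or $m_{\iota r}$, respectively. The stabilizer has order $8$, and $u_r$ acts as a scalar of order $4$. In suitable coordinates the stabilizer is generated by $\operatorname{diag}(i,i)$ and $\operatorname{diag}(1,-1)$. Dividing by the subgroup $\{\operatorname{diag}(\pm1,\pm1)\}$ leaves the action of $-1$ on $\mathbb C^2$. So the quotient has type $A_1$. ∎

Repeatedly blowing up the singular curves gives a projective crepant resolution $U\to Y$. Along the image of $\Sigma$, it is the product of $B$ with the minimal resolution. Let $f\colon U\to B$ be the induced projective morphism. Its fibres are connected, and it is smooth over $B\setminus\{1\}$.

**Proposition 2.3.** *All the sheaves $R^if_*\mathbb Q$ are locally constant on $B$.*

*Proof.* Fix $t\ne1$. We first establish three facts.

*(a) The fibre $U_1$ is irreducible.* The element $u_\iota$ exchanges the components of $C_1$ in both factors, while $u_a$ does so only in the second factor. Hence $G$ is transitive on the four components of $Z_1$, and $Y_1$ is irreducible. The map $U_1\to Y_1$ only replaces finitely many points by curves, and $U_1$ has pure dimension two.

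*(b) We have $b_1(U_t)=b_3(U_t)=0$.* Since $\iota$ acts as $-1$ on $H^1(C_t,\mathbb Q)$, we have $H^1(C_t\times C_t,\mathbb Q)^G=0$. Resolving rational double points does not change $b_1$.

*(c) We have $e(U_1)=e(U_t)$.* By Lemma 2.2 it suffices to show that $e(Y_1)=e(Y_t)$. We compute $e(Z_1^g)-e(Z_t^g)$ for each $g\in G$.

* For the identity, the difference is $\big((-4)^2+64\big)-(-12)^2=-64$.
* For each of the four reflections, it is $(-4+8)-(-12)=16$.
* For every other element it is $0$, because the fixed locus is a disjoint union of sections.

The sum is $-64+4\cdot16=0$. Formula (1) gives (c).

The decomposition theorem [BBD] now gives

$$
Rf_*\mathbb Q\cong\bigoplus_i (j_*\mathcal V^i)[-i]\ \oplus\ \bigoplus_i\mathcal S^i[-i].
$$

Here $j\colon B\setminus\{1\}\hookrightarrow B$ is the inclusion, $\mathcal V^i$ is the local system with fibre $H^i(U_t,\mathbb Q)$, and $\mathcal S^i$ is a skyscraper sheaf at $1$. Since $U$ is a smooth threefold, Verdier duality gives $\dim\mathcal S^i=\dim\mathcal S^{6-i}$. If $T$ is the local monodromy at $1$, then

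$$
H^i(U_1,\mathbb Q)\cong H^i(U_t,\mathbb Q)^T\oplus\mathcal S^i .
$$

By (a), $\mathcal S^i=0$ for $i\ge4$, and hence also for $i\le2$. By (b) and (c),

$$
0=e(U_t)-e(U_1)=\big(b_2(U_t)-\dim H^2(U_t,\mathbb Q)^T\big)+\dim\mathcal S^3 .
$$

Both summands are nonnegative, so both vanish. Thus every $\mathcal S^i$ is zero, and $T$ is trivial in every degree. ∎

## 3. Cyclic base change

For a variety $T\to B$, write $T^{[n]}$ for its base change under $t=s^n$. The group $\mu_n$ acts faithfully on $T^{[n]}$ by multiplying $s$.

We use functorial resolution of singularities [Ko2, Theorem 3.36]. This is a projective resolution that is an isomorphism over the smooth locus and commutes with smooth morphisms. In particular, actions of algebraic groups lift to it.

**Proposition 3.1.** *There is an integer $M>16$ with the following property. For every $N\geq1$, with $n=MN$, the variety $U^{[n]}$ has a smooth projective $\mu_n$-equivariant compactification $X$ such that:*

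1. *$s$ extends to a morphism $X\to\mathbb P^1$, and $s^{-1}(\mathbb C^*)=U^{[n]}$;*
2. *the subgroup $\mu_N\subset\mu_n$ acts trivially on $H^*(X,\mathbb Q)$.*

*Proof.* Choose a smooth projective compactification $\overline U$ of $U$ on which $f$ extends to a morphism to $\mathbb P^1$, and whose boundary has simple normal crossings. Since $f$ is proper, the boundary is the union of the fibres over $0$ and $\infty$. Choose $M>16$ divisible by:

* the multiplicities of all components of these two fibres;
* the order of every root of unity that is a monodromy eigenvalue of one of the local systems $R^if_*\mathbb C$ on $B$.

Let $X'$ be the base change of $\overline U\to\mathbb P^1$ under $t=s^n$, and let $\rho\colon X\to X'$ be its functorial resolution. Then (1) holds.

Put $\partial'=X'\setminus U^{[n]}$ and $\partial=\rho^{-1}(\partial')$. There is an equivariant exact sequence

$$
H^i_c(U^{[n]},\mathbb C)\longrightarrow H^i(X,\mathbb C)\longrightarrow H^i(\partial,\mathbb C).
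$$

Complex representations of $\mu_N$ are semisimple, so it suffices to show that $\mu_N$ acts trivially on the two outer terms.

*The interior.* For $\lambda\in\mu_n$, let $L_\lambda$ be the rank one local system on $B$ with monodromy $\lambda$. We have

$$
H_c^*(U^{[n]},\mathbb C)=\bigoplus_{\lambda\in\mu_n}H^*_c(U,f^*L_\lambda),
$$

and a suitable generator of $\mu_n$ acts on the summand indexed by $\lambda$ as multiplication by $\lambda$.

A local system on $\mathbb C^*$ whose monodromy does not have the eigenvalue $1$ has no compactly supported cohomology. By Proposition 2.3 and the Leray spectral sequence, only summands with $\lambda^M=1$ can be nonzero. The group $\mu_N$ acts trivially on those summands.

*The boundary.* The group $\mu_N$ fixes $\partial'$ pointwise. By the Leray spectral sequence for $\partial\to\partial'$ and semisimplicity, it suffices to show that $\mu_N$ acts trivially on $H^*(\rho^{-1}(p),\mathbb C)$ for each $p\in\partial'$.

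After replacing $s$ by $1/s$ if necessary, the pair $(X',p)$ is étale locally and equivariantly isomorphic to the origin of

$$
X''=\{s^{n}=z_1^{m_1}\cdots z_k^{m_k}\}\subset\mathbb A^4,\qquad 1\le k\le3,\quad m_1\mid M .
$$

By functoriality, $\rho^{-1}(p)$ is equivariantly isomorphic to the fibre over the origin in the resolution of $X''$.

Let $\lambda\in\mathbb C^*$ act on $X''$ by

$$
s\mapsto\lambda s,\qquad z_1\mapsto\lambda^{n/m_1}z_1,
$$

fixing the other coordinates. Since $N$ divides $n/m_1$, this extends the given action of $\mu_N$. It lifts to the resolution and preserves the fibre over the origin. As $\mathbb C^*$ is connected, it acts trivially on the cohomology of that fibre. ∎

## 4. Proof of Theorem A

Let $X$ be as in Proposition 3.1. We show that $X$ is of general type by writing down pluricanonical forms.

For $0\le m\le6$, the form $x^m\,dx/y$ is holomorphic on every smooth $C_t$. Up to a constant factor, its squared $L^2$ norm is

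$$
I_m(t)=\int_{\mathbb C}\frac{|x|^{2m}}{|(x^8-1)^2+4tx^8|}\,dA(x).
$$

**Lemma 4.1.** *As $t\to t_0\in\{0,1\}$, we have $I_m(t)=O\big(\big|\log|t-t_0|\big|\big)$. As $t\to\infty$, we have $I_m(t)=O(|t|^{-1/4})$.*

*Proof.* As $t\to t_0$, the roots of the denominator collide in pairs $\alpha,\beta$, with $|\alpha-\beta|\asymp|t-t_0|^{1/2}$. The integral of $|(x-\alpha)(x-\beta)|^{-1}$ over a fixed disc is $O\big(\big|\log|\alpha-\beta|\big|\big)$. This gives the first estimate.

For large $t$, factor the polynomial as $(x^8-\lambda)(x^8-\lambda^{-1})$ with $|\lambda|\asymp|t|$. The substitution $x\mapsto1/x$ exchanges $m$ and $6-m$, so it suffices to integrate over $|x|\ge1$. In that region, $|x^8-\lambda^{-1}|\ge|x|^8/2$. The integral is therefore at most

$$
2\int_{\mathbb C}\frac{|x|^4}{|x^8-\lambda|}\,dA
=2|\lambda|^{-1/4}\int_{\mathbb C}\frac{|x|^4}{|x^8-1|}\,dA ,
$$

and the last integral converges. ∎

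**Proposition 4.2.** *The threefold $X$ is of general type.*

*Proof.* For $\psi$ in the linear span of $1,x_1,x_2,s$, consider the form

$$
\omega_\psi=\psi\,s\,(x_1^4-x_2^4)\,\frac{dx_1}{y_1}\wedge\frac{dx_2}{y_2}\wedge ds
$$

on the smooth threefold $Z^{[n]}$. The exponents of $x_1$ and $x_2$ are at most $5$. So $\omega_\psi$ is regular away from the exceptional curves and the double curves of the singular fibres, and hence regular everywhere. It vanishes along $R^{[n]}$, since $x_2=i^jx_1$ on each component of that divisor.

The forms $s^{\pm1}\omega_\psi$ are linear combinations of forms

$$
s^k\,\frac{x_1^m\,dx_1}{y_1}\wedge\frac{x_2^{m'}dx_2}{y_2}\wedge ds,
\qquad 0\le k\le3,\quad 0\le m,m'\le5 .
$$

The squared $L^2$ norm of such a form is a constant times

$$
\int_{\mathbb C^*}|s|^{2k}\,I_m(s^n)\,I_{m'}(s^n)\,dA(s).
$$

By Lemma 4.1 the integrand is locally integrable on $\mathbb C$, and it is $O(|s|^{6-n/2})$ at infinity. Since $n>16$, the integral converges. Thus $s^{\pm1}\omega_\psi$ is square integrable.

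Now put

$$
\Omega_\psi=\prod_{g\in G}g^*\omega_\psi .
$$

This is a $G$-invariant $32$-canonical form vanishing to order at least $32$ along the ramification divisor $R^{[n]}$. It therefore descends to a regular $32$-canonical form on $Y^{[n]}$. It remains regular on the crepant resolution $U^{[n]}$.

We claim that $\Omega_\psi$ is regular on $X$. By the inequality of arithmetic and geometric means, the density

$$
|s^{\pm32}\Omega_\psi|^{2/32}=\prod_{g\in G}|g^*(s^{\pm1}\omega_\psi)|^{2/32}
$$

is integrable. Hence $\operatorname{ord}_\Delta(s^{\pm32}\Omega_\psi)>-32$ for every boundary prime divisor $\Delta\subset X$. By Proposition 3.1(1), $\operatorname{ord}_\Delta(s)\ne0$. Choosing the appropriate sign gives

$$
\operatorname{ord}_\Delta\Omega_\psi>32\,|\operatorname{ord}_\Delta s|-32\ge0 .
$$

So $\Omega_\psi\in H^0(X,32K_X)$.

Let $K$ be the field generated over $\mathbb C$ by the ratios of sections of $32K_X$. For each $z\in\{x_1,x_2,s\}$ and each $c\in\mathbb C$, it contains

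$$
\Omega_{c-z}/\Omega_1=\prod_{g\in G}(c-g^*z).
$$

By interpolation, $K$ contains the coefficients of this monic polynomial in $c$. Hence $x_1,x_2,s$ are algebraic over $K$. They are algebraically independent over $\mathbb C$, so $K$ has transcendence degree three. ∎

Propositions 3.1 and 4.2 give a smooth threefold of general type with $\mu_N\subset\operatorname{Aut}_{\mathbb Q}(X)$.

To compute $h^{i,0}(X)$, fix $t\neq1$. The nontrivial elements of $G$ with fixed points on $C_t\times C_t$ are three maps $u_h$ with $16$ fixed points each, the four reflections, and four further maps $m_h$ with $4$ fixed points each. So (1) gives

$$
e(Y_t)=\tfrac1{32}(144+3\cdot16-4\cdot12+4\cdot4)=5 .
$$

The stabilizers found in Lemma 2.2 show that $Y_t$ has one $A_3$ point and two $A_1$ points. Hence $e(U_t)=10$.

On $C_t\times C_t$ we have $K^2=288$, $K\cdot R_t=96$ and $R_t^2=-48+16=-32$. Therefore

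$$
K_{U_t}^2=\tfrac1{32}(K-R_t)^2=2 .
$$

Noether's formula gives $\chi(\mathcal O_{U_t})=1$. Since $q(U_t)=0$, we get $p_g(U_t)=0$. Thus $X$ is fibred over $\mathbb P^1$ by surfaces with no nonzero holomorphic forms of positive degree, and so $X$ has none either.

Taking products of $X$ with curves of genus two gives unbounded groups in every dimension at least three. In dimensions one and two, boundedness is classical and due to Cai [Cai], respectively. This proves Theorem A. ∎

## 5. Two fourfolds, and the proof of Theorem B

The rest of the paper is independent of Sections 2–4, and we reset the notation.

Let $E$ be an elliptic curve, and put $A=E^4$. Call a rank one local system on $A$ *generic* if its restriction to each of the four factors is nontrivial. We denote its pullbacks by the same letter. A nontrivial rank one local system on $E$, over any field, has no cohomology.

**Proposition 5.1.** *For each $\ell\in\{2,3\}$ there are a smooth projective fourfold $X_\ell$ of general type and a generically finite morphism $X_\ell\to A$ such that:*

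1. *$\pi_1(X_\ell)\to\pi_1(A)$ is an isomorphism;*
2. *$H^*(X_\ell,L)=0$ for every generic $L$ over a field of characteristic different from $\ell$.*

### 5.1. The quotients

Let $\zeta=e^{2\pi i/3}$. Define integers $d_j$ and a subgroup $H=\langle g,h\rangle\subset\prod_{j=1}^4\mu_{d_j}$ as follows.

| $\ell$ | $(d_1,d_2,d_3,d_4)$ | $g$ | $h$ | order of $H$ |
|---|---|---|---|---|
| $2$ | $(4,4,2,2)$ | $(i,i,-1,1)$ | $(1,-1,-1,-1)$ | $8$ |
| $3$ | $(3,3,3,3)$ | $(\zeta,\zeta,\zeta,1)$ | $(1,\zeta,\zeta^2,\zeta)$ | $9$ |

Let $C_j\to E$ be a $\mu_{d_j}$-cover obtained by taking the $d_j$-th root of a reduced divisor of degree $d_j$. Then $C_j$ has genus at least two. Put

$$
Z=C_1\times C_2\times C_3\times C_4,\qquad Y=Z/H .
$$

Locally over $A$, the map $Z\to A$ is equivariantly isomorphic to a restriction of the linear model

$$
\mathbb C^4\to\mathbb C^4,\qquad(x_j)\mapsto(x_j^{d_j}).
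$$

All local computations below take place in this model.

For $\ell=3$, every nonidentity element of $H$ has exactly three eigenvalues different from $1$. For $\ell=2$, the nonidentity elements are

$$
(\pm i,\pm i,-1,1),\quad(\pm i,\mp i,1,-1),\quad(-1,-1,1,1),\quad(\pm1,\mp1,-1,-1).
$$

In both cases there are no pseudoreflections, and every nonidentity element has age at least one. By the Reid–Tai criterion [Re, (4.11)], $Y$ has canonical singularities. Since $Z\to Y$ is étale in codimension one, $K_Y$ is ample. Every resolution of $Y$ is therefore of general type.

### 5.2. The fundamental group

Resolving quotient singularities does not change the fundamental group [Ko1, Theorem 7.8]. So it suffices to prove (1) for $Y$.

The orbifold fundamental group of $C_j/\mu_{d_j}$ is

$$
T_j=\big\langle\alpha,\beta,\gamma_1,\dots,\gamma_{d_j}\ \big|\ \gamma_k^{d_j}=1,\ [\alpha,\beta]\gamma_1\cdots\gamma_{d_j}=1\big\rangle .
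$$

It surjects onto $\pi_1(E)\times\mu_{d_j}$, and each $\gamma_k$ maps to $(0,e^{2\pi i/d_j})$. The kernel $K_j$ is generated by the elements $\gamma'\gamma''^{-1}$, where $\gamma'$ and $\gamma''$ run through the conjugates of the $\gamma_k$. Indeed, killing these elements identifies all the $\gamma_k$ with one central element. The last relation then becomes $[\alpha,\beta]=1$, and the quotient is $\mathbb Z^2\times\mathbb Z/d_j$.

Let $\Gamma\subset\prod T_j$ be the preimage of $H$, so that $Y$ is the quotient of a product of four discs by $\Gamma$. By Armstrong's theorem [Ar], $\pi_1(Y)=\Gamma/\Gamma_0$, where $\Gamma_0$ is generated by the elements having a fixed point.

For each $j$, one of $g,h$ has $j$-th coordinate $e^{2\pi i/d_j}$. Lift its other coordinates to powers of the respective elements $\gamma_1$. Lift its $j$-th coordinate once to $\gamma'$ and once to $\gamma''$. Both lifts have fixed points, and taking their quotient shows that $K_j\subset\Gamma_0$.

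Finally, $\Gamma/\prod K_j=\pi_1(A)\times H$, and the image of $\Gamma_0$ in this group is exactly $\{0\}\times H$. This proves (1) for every resolution of $Y$.

### 5.3. Acyclic resolutions

Fix a generic $L$ as in (2). We may assume that its coefficient field is algebraically closed.

Let $T$ be a smooth projective variety, possibly disconnected, with an $H$-action and an $H$-invariant morphism to $A$. Call $T$ *acyclic* if $H^*(T,L)^H=0$. Since $|H|$ is invertible in the coefficient field, this is equivalent to $H^*(T/H,L)=0$. We use the following rules.

* If each component of $T/H$ maps isomorphically onto a translate of a nonempty product of factors of $A$, then $T$ is acyclic.
* If $T$ is acyclic, so is the projectivization of an equivariant vector bundle on $T$, and so is any smooth quotient of $T$ by a subgroup of $H$.
* The blow-up of an acyclic variety along a smooth, invariant, acyclic centre is acyclic.

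These follow from the Künneth, projective bundle and blow-up formulas.

**Lemma 5.2.** *The variety $Z$ is acyclic.*

*Proof.* Write $L=L_1\boxtimes\dots\boxtimes L_4$. The $\mu_{d_j}$-invariant part of $H^*(C_j,L_j)$ is $H^*(E,L_j)=0$. So every character $(c_1,\dots,c_4)\in\prod\mathbb Z/d_j$ occurring in $H^*(Z,L)$ has all $c_j\ne0$. Suppose that such a character is trivial on $H$.

If $\ell=3$, triviality on $g$ gives $c_1+c_2+c_3=0$, which forces $c_1=c_2=c_3$. Triviality on $h$ then gives $0=c_2+2c_3+c_4=c_4$, a contradiction.

If $\ell=2$, then $c_3=c_4=1$. Triviality on $h$ forces $c_2=2$. Triviality on $g$ gives $c_1+c_2+2c_3\equiv0\pmod4$. Hence $c_1=0$, a contradiction. ∎

We now resolve $Y$ using only the operations listed above.

**The case $\ell=3$.** The fixed locus of $g$ is a disjoint union of copies of $C_4$. Each has quotient $E$ under $H$, so this locus is acyclic. Blow it up and divide by $\langle g\rangle$. The result $Z'$ is smooth and acyclic. Its charts are

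$$
\Big(x_1^3,\frac{x_2}{x_1},\frac{x_3}{x_1},x_4\Big),\qquad
\Big(x_2^3,\frac{x_1}{x_2},\frac{x_3}{x_2},x_4\Big),\qquad
\Big(x_3^3,\frac{x_1}{x_3},\frac{x_2}{x_3},x_4\Big).
$$

In these charts $h$ has weights $(0,1,2,1)$, $(0,2,1,1)$ and $(0,1,2,1)$ modulo $3$. Its fixed locus is therefore a disjoint union of smooth curves, each mapping isomorphically onto a translate of one of the first three factors of $A$. These curves are acyclic. Their normal bundles split as $N_1\oplus N_2$, where $N_1$ has rank two and weight $1$, and $N_2$ has rank one and weight $2$.

Blow up these curves. The new fixed locus is the disjoint union of the acyclic varieties $\mathbb P(N_1)$ and $\mathbb P(N_2)$. Their normal weights are $(1,1)$ and $(2,2,2)$, respectively. Blow up both. The fixed locus of $h$ is now a divisor, so the quotient by $h$ is smooth. This quotient is an acyclic resolution $X_3$ of $Y$.

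**The case $\ell=2$.** There are three steps. In each, we blow up the fixed locus of an involution and then divide by that involution, which gives a smooth variety.

*Step 1.* The fixed locus of $g^2$ is a disjoint union of copies of $C_3\times C_4$. The group $H$ acts on each through the whole of $\mu_2\times\mu_2$, with quotient $E^2$. So the centre is acyclic. The resulting variety has charts $(u,v,x_3,x_4)$, where

$$
(u,v)=(x_1^2,\,x_2/x_1)\qquad\text{or}\qquad(u,v)=(x_2^2,\,x_1/x_2).
$$

In both charts, $g$ acts with signs $(-,+,-,+)$ and $h$ acts with signs $(+,-,-,-)$.

*Step 2.* The fixed locus of $g$ is now $\{u=x_3=0\}$. It is a disjoint union of copies of $\mathbb P^1\times C_4$, and it is acyclic. The resulting variety has charts

$$
(u^2,\;x_3/u,\;v,\;x_4)\qquad\text{and}\qquad(x_3^2,\;u/x_3,\;v,\;x_4).
$$

In each of them, $h$ acts with signs $(+,-,-,-)$.

*Step 3.* The fixed locus of $h$ is a disjoint union of smooth curves, with local coordinates $x_1^4$, $x_2^4$ or $x_3^2$. Each maps isomorphically onto a translate of a factor of $A$. (There are two curves over each relevant translate of the third factor. They are distinguished globally by the two coordinate points of the $\mathbb P^1$ created in Step 1.) So this centre is also acyclic, and the resulting variety is an acyclic resolution $X_2$ of $Y$.

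The varieties $X_\ell$ do not depend on $L$. The group $H$ acts trivially on them, so acyclicity means that $H^*(X_\ell,L)=0$. This proves Proposition 5.1. ∎

### 5.4. Proof of Theorem B

Take $X=X_3$. Let $X^{(N)}\to X$ be the cover defined by the surjection

$$
\pi_1(X)=(\mathbb Z^2)^4\longrightarrow(\mathbb Z/N)^2,\qquad(v_1,\dots,v_4)\mapsto v_1+\dots+v_4 .
$$

Every nontrivial complex character of $(\mathbb Z/N)^2$ defines a generic local system. By Proposition 5.1(2), the corresponding eigenspace of $H^*(X^{(N)},\mathbb C)$ is zero. Hence $H^*(X,\mathbb Q)\to H^*(X^{(N)},\mathbb Q)$ is an isomorphism. ∎

## 6. Proof of Theorem C

Put $V=X_2\times X_3$. It is an eightfold of general type and maximal Albanese dimension, and

$$
\pi:=\pi_1(V)=\pi_1(E^8)\cong\mathbb Z^{16}.
$$

Choose a primitive element $\delta_j$ in the fundamental group of the $j$-th factor of $E^8$. Choose a homomorphism $\theta\colon\pi\to\mathbb Z$ with $\theta(\delta_j)=1$ for $j=1,\dots,8$.

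No field has both characteristic $2$ and characteristic $3$. So Proposition 5.1, the Künneth formula and duality between homology and cohomology give the following. For **every** field $k$ and every character $\chi\colon\pi\to k^*$,

$$
\chi(\delta_j)\ne1\ \text{ for all }j\quad\Longrightarrow\quad H_*(V,k_\chi)=0 .\tag{3}
$$

### 6.1. The fibration over the circle

We use two classical results.

* **Wall** [Wa]. Let $T$ be a connected finite-dimensional CW complex whose fundamental group is finitely presented and has Noetherian integral group ring. If the homology of the universal cover of $T$ is finitely generated over that ring, then $T$ is finitely dominated.
* **Farrell** [Fa]; see also [Si]. Let $T$ be a closed connected smooth manifold of dimension at least six, and let $\theta\colon\pi_1(T)\to\mathbb Z$ be surjective. If the associated infinite cyclic cover is finitely dominated and $\operatorname{Wh}(\pi_1(T))=0$, then $\theta$ is induced by a smooth fibre bundle $T\to S^1$.

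The Whitehead group of a free abelian group vanishes [BHS]. It therefore suffices to show that the homology of the universal cover $\widetilde V$ is finitely generated over $R_0=\mathbb Z[\ker\theta]$.

Put $R=\mathbb Z[\pi]$ and

$$
\Delta=\prod_{j=1}^8(\delta_j-1)\in R .
$$

The cellular chain complex $C_\bullet$ of $\widetilde V$ is a bounded complex of finitely generated free $R$-modules. Let $\mathfrak p$ be a prime ideal not containing $\Delta$. By (3), the complex $C_\bullet\otimes_R\kappa(\mathfrak p)$ is exact. By Nakayama's lemma, so is $(C_\bullet)_{\mathfrak p}$. Thus the finitely generated $R$-module $H_*(\widetilde V,\mathbb Z)$ is supported on $\{\Delta=0\}$, and some power $\Delta^m$ annihilates it.

Write $R=R_0[\delta_1^{\pm1}]$. Each $\delta_j/\delta_1$ is a unit of $R_0$. So $\Delta$ is a polynomial in $\delta_1$ whose leading and constant coefficients are units of $R_0$. It follows that $R/(\Delta^m)$ is a finitely generated $R_0$-module, and hence so is $H_*(\widetilde V,\mathbb Z)$. This proves part (1) in dimension eight.

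### 6.2. Integral cohomology

Let $F$ be the fibre of the resulting bundle $V\to S^1$, and let $T$ be the monodromy on $H^*(F,\mathbb Z)$.

Apply (3) to the characters $\gamma\mapsto\lambda^{\theta(\gamma)}$ with $\lambda\in\mathbb C^*\setminus\{1\}$. The Wang sequence shows that $1$ is the only eigenvalue of $T$ on $H^*(F,\mathbb C)$.

Budur, Liu and Wang [BLW] proved that, for any infinite cyclic cover of a compact Kähler manifold, the deck transformation acts semisimply on the $\mathbb C[\mathbb Z]$-torsion part of the complex homology. Our infinite cyclic cover is $F\times\mathbb R$, so all of its homology is torsion. Hence $T$ is the identity on $H^*(F,\mathbb Q)$. It therefore has finite order $m$ on the finitely generated group $H^*(F,\mathbb Z)$.

Let $N$ be prime to $m$ and to the order of the torsion subgroup of $\operatorname{coker}(T-1)$. Let $V^{(N)}$ be the cyclic cover defined by $\theta\bmod N$, and let $\sigma$ generate its deck group. Since $T^N$ and $T$ generate the same group, $T^N-1$ and $T-1$ have the same kernel and the same image. The Wang sequence of $V^{(N)}$ therefore reads

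$$
0\to\operatorname{coker}\big(T-1\mid H^{i-1}(F,\mathbb Z)\big)\to H^i(V^{(N)},\mathbb Z)\to\ker\big(T-1\mid H^i(F,\mathbb Z)\big)\to0 .
$$

The automorphism $\sigma$ acts on the two outer terms through a power of $T$, hence trivially.

For $x\in H^i(V^{(N)},\mathbb Z)$, the class $y=\sigma^*x-x$ thus lies in the left-hand term and is fixed by $\sigma$. Consequently

$$
x=(\sigma^*)^Nx=x+Ny .
$$

By the choice of $N$, this forces $y=0$. This proves part (2) in dimension eight.

For $n>8$, take the product of $V$ with $n-8$ curves of genus two. Part (1) is clearly preserved. Part (2) is preserved by the Künneth formula, since curves have torsion-free cohomology. ∎
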